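\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\ms}{\mu^\sharp}
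\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title[A Dini-$\beta$ criterion without rectifiability]{A Dini-$\beta$ criterion for caloric measure\\ without rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega$ be a domain in space-time whose time slices are NTA domains and move in a $1/2$-H\"older way. Nothing is assumed about the dimension or the rectifiability of $\partial\Omega$. We prove that an arbitrary finite measure $\mu$ on $\partial\Omega$ is absolutely continuous with respect to caloric measure exactly on the set where
\[
\int_0^1\beta_\mu(\bx,r)^2\,\frac{dr}{r}<\infty .
\]
Here $\beta_\mu$ measures the distance of the free heat potential of $\mu$ from polynomials on the complement of $\Omega$. For doubling $\mu$, the corresponding Carleson condition is equivalent to $A_\infty$.

We deduce that half a derivative in time makes caloric measure equivalent to the harmonic measure of the time slices, also when these are fractal. For a snowflake translated along a path of small $1/2$-H\"older norm, we show that a square Dini condition on the path is necessary and sufficient for absolute continuity.
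\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$. We write points of $\R^n\times\R$ as $\bX=(X,t)$, and $Q(\bX,r)$ denotes the open ball for the parabolic norm $\|(X,t)\|=\max(|X|,|t|^{1/2})$. For an open set $\Omega\subset\R^n\times\R$, let $\Omega_t=\{X:(X,t)\in\Omega\}$, and let $d(X,t)$ be the signed distance from $X$ to $\partial\Omega_t$, positive in $\Omega_t$.

\begin{definition}
We call $\Omega$ a \emph{moving NTA domain} if every $\Omega_t$ is a (possibly unbounded) NTA domain in the sense of \cite{JK}, with constants $M,r_*$ independent of $t$, and
\begin{equation}\label{eq:motion}
|d(X,t)-d(X,s)|\le L|t-s|^{1/2}\qquad\text{for all }X,t,s.
\end{equation}
\end{definition}

The region above any $Lip(1,1/2)$ graph is an example. So is a von Koch snowflake carried along a $1/2$-H\"older path. We put $\Sigma=\partial\Omega$, fix a pole $\bX_0=(X_0,t_0)\in\Omega$, and let $\omega$ be the caloric measure of $\Omega$ with this pole.

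Let $\Gamma$ be the heat kernel. The backward heat potential of a finite measure $\mu$ on $\Sigma$ is
\[
\cS\mu(\bY)=\int\Gamma(\bz-\bY)\,d\mu(\bz).
\]
Let $\cP$ be the space of polynomials $P$ of parabolic degree at most $N$ with $\partial_tP+\Delta P=0$. Here $N\ge N_0(n,M,L)$ is any sufficiently large integer. For $\bx$ in the support of $\mu$ we define
\begin{equation}\label{eq:beta}
\beta_\mu(\bx,r)=\inf_{P\in\cP}\ \frac1{r^2\mu(Q(\bx,r))}\int_{Q(\bx,r)\setminus\Omega}|\cS\mu-P|\,d\bY .
\end{equation}
No boundary value problem has to be solved to compute this number. Our main result says that it determines the measure class of $\omega$.

\begin{theorem}\label{thm:main}
Let $\Omega$ be a moving NTA domain, let $\mu$ be any finite Borel measure on $\Sigma$, and put
\[
\cD_\mu=\Big\{\bx:\int_0^1\beta_\mu(\bx,r)^2\,\frac{dr}r<\infty\Big\}.
\]
In $\{t<t_0\}$, the restriction of $\mu$ to $\cD_\mu$ is absolutely continuous with respect to $\omega$, and its restriction to $\Sigma\setminus\cD_\mu$ is singular. In particular, the following are equivalent:
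\begin{itemize}
\item[(a)] $\mu\ll\omega$ in $\{t<t_0\}$.
\item[(b)] $\int_0^1\beta_\mu(\bx,r)^2\frac{dr}r<\infty$ for $\mu$ almost every $\bx$ in $\{t<t_0\}$.
\end{itemize}
\end{theorem}

There is a scale invariant counterpart. A property holds \emph{near} $\bx_0\in\Sigma$ if it holds, with uniform constants, for all cubes centered on $\Sigma$ and contained in some neighborhood of $\bx_0$. We write $\omega\in A_\infty(\mu)$ if for each $\eps>0$ there is $\eps'>0$ such that $\omega(B)\le\eps'\omega(Q)$ implies $\mu(B)\le\eps\mu(Q)$ for Borel sets $B\subset Q$. For doubling measures this is the usual $A_\infty$ relation, and it implies mutual absolute continuity.

\begin{theorem}\label{thm:Ainf}
Let $\Omega$ be a moving NTA domain, let $\bx_0\in\Sigma\cap\{t<t_0\}$, and let $\mu$ be a finite measure on $\Sigma$ such that, near $\bx_0$,
\begin{equation}\label{eq:mudoubling}
0<\mu(Q(\bx,R))\le C(R/r)^{n+N}\mu(Q(\bx,r)),\qquad r\le R.
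\end{equation}
The following are equivalent:
\begin{itemize}
\item[(a)] $\omega\in A_\infty(\mu)$ near $\bx_0$.
\item[(b)] Near $\bx_0$ the Carleson condition
$\int_{Q(\bx,R)}\int_0^R\beta_\mu(\by,r)^2\frac{dr}r\,d\mu(\by)\le C\mu(Q(\bx,R))$ holds.
\end{itemize}
\end{theorem}

The question of which measures are absolutely continuous with respect to $\omega$ has mostly been studied for the surface measure $\sigma$. Dahlberg \cite{Dah} settled the elliptic problem in Lipschitz domains. Kaufman and Wu \cite{KW} found that on a $Lip(1,1/2)$ graph the caloric, adjoint caloric and surface measures can be pairwise singular. Lewis and Silver \cite{LS} recovered absolute continuity in one space dimension under a square Dini condition on the modulus of continuity. Lewis and Murray \cite{LM} proved $A_\infty$ for graphs with half a time derivative in $BMO$, and Bortz, Hofmann, Martell and Nystr\"om \cite{BHMN} proved the converse. See \cite{HLN,NS} for parabolic uniformly rectifiable boundaries that are not graphs, and \cite{BGHH,BHHW,MMP} for recent progress on the geometric side.

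Our starting point is the theorem of Bortz, Egert, Ferris and Saari \cite{BEFS}: on a $Lip(1,1/2)$ graph, $\sigma\ll\omega$ if and only if the parabolic Jones numbers are square Dini almost everywhere. They ask how far beyond graphs the sufficiency extends. Theorem \ref{thm:main} gives a necessary and sufficient condition in every moving NTA domain, for every measure in place of $\sigma$. On a graph, $\beta_\mu$ is dominated by the Jones numbers (Proposition \ref{prop:graph}). So the sufficiency in \cite{BEFS} and a local form of the Lewis--Murray theorem are special cases, obtained without Rellich identities or the inversion of layer potentials.

When the slices are fractal there is no useful surface measure, but there is a natural substitute. Suppose that the slices have uniformly bounded diameter. Choose a Borel map $t\mapsto p(t)$ with $\inf_td(p(t),t)>0$. Let $\eta_t$ and $G(\cdot,t)$ be the \emph{harmonic} measure and the \emph{harmonic} Green function of $\Omega_t$ with pole $p(t)$, the latter extended by zero. On a bounded open interval $J\subset(-\infty,t_0)$ put
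\[
d\eta=d\eta_t\,dt .
\]
Changing the poles multiplies $\eta$ by a function bounded above and below. For Lipschitz slices, $\eta$ and $\sigma$ have the same null sets by Dahlberg's theorem. We measure the motion by
\[
b(\bx,r)=\inf_{G_0}\bigg(\frac{\int_{Q(\bx,r)}|G(X,t)-G_0(X)|^2\,dX\,dt}{\int_{Q(\bx,r)}G^2\,dX\,dt}\bigg)^{1/2},
\]
where $G_0$ runs over all functions independent of time.

\begin{theorem}\label{thm:slices}
In this setting, $\eta\ll\omega$ on the set where $\int_0^1b(\bx,r)^2\frac{dr}r<\infty$. If $b^2\,d\eta\,\frac{dr}r$ is a Carleson measure near a point $\bx_0\in\Sigma$ with time coordinate in $J$, then $\omega\in A_\infty(\eta)$ near $\bx_0$.
\end{theorem}

Thus the half derivative of Lewis and Murray has a meaning independent of rectifiability: it reduces the parabolic problem to the elliptic one on the slices. The hypothesis is invariant under time reversal, so the conclusion also holds for adjoint caloric measure. For a path $g:\R\to\R^n$ let
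\[
\beta_g(t,r)=\inf_{y\in\R^n}\Big(\fint_{|s-t|<r^2}\frac{|g(s)-y|^2}{r^2}\,ds\Big)^{1/2}.
\]

\begin{corollary}\label{cor:examples}
In the setting of Theorem \ref{thm:slices}, $\omega\in A_\infty(\eta)$ near every point of $\Sigma$ with time coordinate in $J$ in each of the following cases:
\begin{itemize}
\item[(i)] \eqref{eq:motion} also holds with some exponent larger than $1/2$;
\item[(ii)] the slices $\Omega_t$ are monotone in $t$;
\item[(iii)] $\Omega_t=D+g(t)$, and $\beta_g(t,r)^2\,dt\,\frac{dr}r$ is a Carleson measure for the parabolic scaling.
\end{itemize}
If in addition $n=2$ and the slices are simply connected, then Makarov's theorem holds for the heat equation: $\omega$ is carried by a set of parabolic Hausdorff dimension $3$ and vanishes on all sets of smaller dimension.
\end{corollary}

For fractal bodies in rigid motion we also obtain the converse, which gives an analogue of the theorem of \cite{BEFS}. A \emph{blow-up} of $D\subset\R^n$ is a limit of domains $(D-x_j)/r_j$ with $x_j\in\partial D$ and $r_j\to0$.

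\begin{theorem}\label{thm:rigid}
Let $D\subset\R^n$ be a bounded NTA domain, no blow-up of which is invariant under the translations along a line. There is $L_0=L_0(D)>0$ such that if $\Omega_t=D+g(t)$ and $|g(t)-g(s)|\le L_0|t-s|^{1/2}$, then $\eta\ll\omega$ on the set
\[
\Big\{(x,t)\in\Sigma:\int_0^1\beta_g(t,r)^2\,\frac{dr}r<\infty\Big\},
\]
and $\eta\perp\omega$ on its complement.
\end{theorem}

The von Koch snowflake satisfies the hypothesis. If it is translated by a small multiple of $\sum_{k\ge0}2^{-k}\cos(4^kt)\,e_1$, then $\eta\perp\omega$. We do not prove a converse to Theorem \ref{thm:slices} for general motions, and we do not know whether the smallness of $L_0$ is needed.

Several ingredients have a history. Outside $\Omega$, the potential $\cS\omega$ equals the smooth function $\Gamma(\bX_0-\cdot)$. This identity underlies the work on the one-phase problem \cite{AHMMMTV,MMP}, and Theorem \ref{thm:main} is a sharp stability result for the fact that it characterizes $\omega$. Square functions of the single layer potential of surface measure were used to study harmonic measure in \cite{HM,HMM}. David, Jeznach and Julia \cite{DJJ} made the potential of a Cantor measure nearly constant in order to compare it with harmonic measure. Our $\alpha$-numbers are variants of those in \cite{Tol,ADT,Orp}, and the entropy estimate is in the spirit of \cite{FKP}. To our knowledge, no criterion for general measures was known before, even in cylinders.

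Section \ref{sec:prelim} collects boundary estimates. Section \ref{sec:nec} proves the necessity in Theorems \ref{thm:main} and \ref{thm:Ainf}. In Section \ref{sec:green} we glue the polynomials in \eqref{eq:beta} into an approximate Green function and compare it with the true one. This gives the sufficiency in Section \ref{sec:suff}. Sections \ref{sec:geom} and \ref{sec:rigid} contain the applications.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $\cH=\partial_t-\Delta$, $\cH^*=-\partial_t-\Delta$, $\delta=\dist(\cdot,\Sigma)$ and $\mu(\varphi)=\int\varphi\,d\mu$. By \eqref{eq:motion}, $\Sigma=\{d=0\}$ and $\delta\le|d|\le(1+L)\delta$. Every small cube $Q(\bx,r)$ with $\bx\in\Sigma$ therefore contains a cube of radius $cr$ inside $\Omega$ and one outside. We call these \emph{corkscrew cubes}. In particular $\Sigma$ is porous and has Lebesgue measure zero.

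All statements are local. We fix $\bx_0\in\Sigma\cap\{t<t_0\}$. From now on, lower case bold letters denote points of $\Sigma$ close to $\bx_0$, and radii are small unless they occur in a supremum or a sum over all scales. Implicit constants may depend on $\Omega$, $N$, $\bX_0$, $\bx_0$ and the total mass of $\mu$. Sums over radii run over integer powers of $2$. For each such $\rho$ we fix a maximal $\rho$-separated set $\cZ_\rho\subset\Sigma$. The Besicovitch covering theorem holds for our cubes \cite{Itoh}, so the differentiation theorems hold for all Radon measures.

Let $\cG(\bZ,\bY)\le\Gamma(\bZ-\bY)$ be the Green function of $\Omega$, caloric in $\bZ$ and extended by zero. The function $v=\cG(\bX_0,\cdot)$ is positive in $\Omega\cap\{t<t_0\}$, and
\begin{equation}\label{eq:balayage}
v=\Gamma(\bX_0-\cdot)-\cS\omega\quad\text{a.e. in }\R^{n+1};
\end{equation}
see \cite{Wat}. Hence $\cH^*v=-\omega$ near $\bx_0$.

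\subsection{Boundary estimates}
A \emph{solution} in a cube $Q$ is a continuous function on $Q$ that vanishes off $\Omega$ and is caloric in $Q\cap\Omega$. \emph{Adjoint solutions} are defined in the same way. The next lemma is known in closely related settings \cite{FSY,HLN,FG}. We include a proof, which follows \cite{FSY} and \cite{DSS}.

\begin{lemma}\label{lem:bdry}
There are $\theta\in(0,1)$ and $\gamma=\gamma(n,M,L)\ge1$ such that the following holds for $Q=Q(\bx,r)$.
\begin{itemize}
\item[(i)] A solution or adjoint solution $w$ in $Q$ satisfies $|w|\lesssim(\delta/r)^\theta\fint_Q|w|$ in $Q(\bx,r/2)$.
\item[(ii)] $\sup_Qv\approx\fint_Qv\approx r^{-n}\omega(Q)$, and $\omega(Q(\bx,R))\lesssim(R/r)^{n+\gamma}\omega(Q)$ for $R\ge r$.
\item[(iii)] Let $w$ be an adjoint solution in $Q$, let $a=(r^2\omega(Q))^{-1}\int_Q|w|$, and let $\by\in Q(\bx,r/4)$. There is a number $h$ with $|h|\lesssim a$ such that $|w-hv|\lesssim(\rho/r)^\theta a\,v$ in $Q(\by,\rho)$ for all $\rho\le r/4$.
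\end{itemize}
\end{lemma}

\begin{proof}
We reverse time and replace $v$ by a solution $u$ that is positive in $\Omega$ near $\bx_0$. Part (i) is standard, since $|w|$ is subcaloric and vanishes on a fixed portion of every backward cube centered on $\Sigma$.

\emph{Harnack chains.} Run through a Harnack chain of a slice, advancing time by $c\rho^2$ in each ball of radius $\rho$. By \eqref{eq:motion} the chain stays in $\Omega$. Two such chains can be joined through corkscrew points of intermediate slices. This gives $C_0$ and $\gamma$, depending only on $n,M,L$, such that
\begin{equation}\label{eq:harnack}
w(\bY)\le C_\eps\,(r/\delta(\bY))^\gamma(r/\delta(\bZ))^\gamma\,w(\bZ)
\end{equation}
whenever $w\ge0$ is caloric in $\Omega\cap Q(\bx,C_0r)$, $\bY,\bZ\in\Omega\cap Q(\bx,r)$, and $\bY$ precedes $\bZ$ by at least $\eps r^2$ in time. If $w$ is a solution, then the factor $(r/\delta(\bY))^\gamma$ can be dropped, after doubling $C_0$. Indeed, $\delta^{-\gamma p}$ is integrable for small $p>0$ by porosity, and the subcaloric function $w$ is bounded by its $L^p$ averages over backward cubes.

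\emph{The backward inequality.} Put $S(r)=\sup_{Q(\bx,r)}u$. We claim that
\begin{equation}\label{eq:backward}
S(r)\lesssim(r/\delta(\bZ))^\gamma u(\bZ),\qquad \bZ\in\Omega\cap Q(\bx,r).
\end{equation}
Fix a small $R_1$ and choose $\rho\in[r,R_1]$ maximizing $\rho^{-\gamma}S(\rho)$. It suffices to prove $S(\rho)\lesssim(\rho/\delta(\bZ))^\gamma u(\bZ)$. Let $T$ be large. If $T\rho>R_1$, this follows from \eqref{eq:harnack} and the positivity of $u$. Otherwise $S(T\rho)\le T^\gamma S(\rho)$. With $\bx=(x,t)$, the maximum principle gives
\[
S(\rho)\le\sup_{B(x,T\rho)}u(\cdot,t-2\rho^2)+Ce^{-cT^2}T^\gamma S(\rho).
\]
We absorb the last term and apply the improved form of \eqref{eq:harnack}. This proves \eqref{eq:backward}.

Taking for $\bZ$ a corkscrew point, we get $S(R)\lesssim(R/r)^\gamma S(r)$ and $\fint_Qu\approx S(r)$. Let $\nu=-\cH u\ge0$. Testing with a cutoff gives $\nu(Q)\lesssim r^nS(r)$. Conversely, let $\tilde u\ge u$ be caloric in $Q$ with the parabolic boundary values of $u$. Then $\int_Q(\tilde u-u)\lesssim r^2\nu(Q)$. By \eqref{eq:backward} and Harnack's inequality, $\tilde u\gtrsim S(r)$ on an exterior corkscrew cube, where $u=0$. This proves (ii).

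\emph{Comparison.} There are $T,\eps>0$ with the following property. Suppose $w$ is a solution in the backward half of $Q(\by,\rho)$, with $w\ge-a$ throughout and $w\ge Ta$ where $d\ge\eps\rho$. Then the same holds with $(\rho/2,a/T)$ in place of $(\rho,a)$. To see this, apply \eqref{eq:harnack} to $w+a$ at scale $C\eps\rho$. In the smaller cube we get $w+a\ge c_0Ta$ where $d\ge\eps\rho/2$, with $c_0$ independent of $\eps$. Take $T=2/c_0$. The subcaloric function $w^-$ is supported in $\{0\le d\le\eps\rho\}$. Iterating its oscillation decay gives $w^-\le Ce^{-c/\eps}a\le a/T$ in the smaller cube, if $\eps$ is small.

Repeating this step shows that $w\ge0$ at the points of the slice of $\by$ that are close to $\by$ and have $\by$ as nearest boundary point. By \eqref{eq:backward}, this applies to $Cau\pm w$ in the situation of (iii), at all $\by\in Q(\bx,3r/4)$ and with $\rho\approx r$. Hence $|w|\lesssim au$ in $Q(\bx,r/2)$.

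Finally, suppose $m_1\le w/u\le m_2$ in $\Omega\cap Q(\by,\rho)$. One of the functions $w-m_1u$ and $m_2u-w$ is at least $\frac12(m_2-m_1)u$ at an early corkscrew point. By \eqref{eq:harnack}, \eqref{eq:backward} and the comparison just proved, it is at least $c(m_2-m_1)u$ in $Q(\by,c\rho)$. So the oscillation of $w/u$ decays geometrically, which is (iii).
\end{proof}

We take $N_0\ge\gamma+2$. Part (i) gives, for $\rho=\|\bZ-\bY\|$ small,
\begin{equation}\label{eq:green}
\cG(\bZ,\bY)\lesssim\rho^{-n}\Big(\frac{\min(\delta(\bY),\delta(\bZ),\rho)}{\rho}\Big)^\theta,
\qquad
\int_{Q(\bx,r)}\cG(\bZ,\bY)\,d\bY\lesssim r^2\Big(\frac{\delta(\bZ)}r\Big)^\theta .
\end{equation}

\subsection{The beta numbers}
Put $U=\cS\mu$, so that $\cH^*U=\mu$, and define
\[
E(\bx,r)=r^{-2}\inf_{P\in\cP}\int_{Q(\bx,r)\setminus\Omega}|U-P|,\qquad
\ms(\bx,r)=\sup_{R\ge r}(r/R)^{n+N}\mu(Q(\bx,R)).
\]
Let $\beta^\sharp=E/\ms\le\beta_\mu$. The weight $\ms$ is nondecreasing in $r$, and it is comparable at nearby cubes of comparable size. Under \eqref{eq:mudoubling} we have $\ms(\bx,r)\approx\mu(Q(\bx,r))$.

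Taylor polynomials of adjoint caloric functions belong to $\cP$. Subtracting that of the potential of $\mu$ restricted to the complement of $Q(\bx,2r)$, we find
\begin{equation}\label{eq:taylor}
E(\bx,r)\le r^{-2}\inf_{P\in\cP}\int_{Q(\bx,r)}|U-P|\lesssim\ms(\bx,r).
\end{equation}
The cubes $Q(\by,R)$ with $\by\in\cZ_\rho$ have overlap at most $C(R/\rho)^{n+2}$, and $N\ge3$. Hence
\begin{equation}\label{eq:packing}
\sum_{\by\in\cZ_\rho\cap Q(\bx,Cr)}\ms(\by,\rho)\lesssim\ms(\bx,r),\qquad\rho\le 2r.
\end{equation}

A \emph{test function at} $(\bx,r)$ is a function $\varphi=\Gamma*h$, where $h$ is supported in $Q(\bx,r)\setminus\Omega$, $|h|\le r^{-2}$, and $\int hP=0$ for all $P\in\cP$. By duality,
\begin{equation}\label{eq:dual}
E(\bx,r)=\sup\{\mu(\varphi):\varphi\text{ is a test function at }(\bx,r)\}.
\end{equation}
A test function is bounded by $C$, is $C/r$-Lipschitz for the parabolic distance, and satisfies $\|\partial_t\varphi\|_2\le\|h\|_2$. The moment conditions give
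\begin{equation}\label{eq:testdecay}
|\nabla^j\partial_t^k\varphi(\bY)|\lesssim_{j,k}R^{-j-2k}(r/R)^{n+N+1},\qquad R=\|\bY-\bx\|\ge2r .
\end{equation}

\section{Absolute continuity implies the Dini condition}\label{sec:nec}

Let
\[
\alpha_1(\bx,r)=\frac{\sup_\psi|\mu(\psi)|}{\omega(Q(\bx,r))},
\]
where $\psi$ is supported in $\overline{Q(\bx,r)}$, is $1/r$-Lipschitz for the parabolic distance, and has $\omega(\psi)=0$. The first lemma is the weak type bound for an intrinsic square function.

\begin{lemma}\label{lem:weak}
For $Q_1=Q(\bx_1,r_1)$ and $\Lambda>0$,
\[
\omega\Big\{\bx\in Q_1:\sum_{r\le r_1}\alpha_1(\bx,r)^2>\Lambda^2\Big\}\lesssim\frac{\mu(Q(\bx_1,2r_1))}\Lambda .
\]
\end{lemma}

\begin{proof}
We may assume that $\mu$ is carried by $Q(\bx_1,2r_1)$. First let $\mu=f\omega$ with $f\in L^2(\omega)$. Index the pairs $(\by,\rho)$, $\by\in\cZ_\rho$, by $i$, and put $Q_i=Q(\by_i,2\rho_i)$. There are $1/\rho_i$-Lipschitz functions $\psi_i$ supported in $\overline{Q_i}$ with $\omega(\psi_i)=0$ such that
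\[
\int_{Q_1}\sum_{r\le r_1}\alpha_1^2\,d\omega\lesssim\sum_i\frac{|\omega(f\psi_i)|^2}{\omega(Q_i)} .
\]
For $\rho_j\le\rho_i$ we have $|\omega(\psi_i\psi_j)|\lesssim(\rho_j/\rho_i)\omega(Q_j)$. Thus $\sum_j|\omega(\psi_i\psi_j)|\lesssim\omega(Q_i)$, and Schur's test bounds the right-hand side by $C\|f\|_{L^2(\omega)}^2$.

For general $\mu$, use the Calder\'on--Zygmund decomposition at height $\Lambda$ on Christ's cubes \cite{Chr} for the doubling measure $\omega$. The good part is covered by the $L^2$ bound. A bad piece $\nu$ has zero total mass and lives on a set of diameter $\ell$. At a point $\bx$ outside a fixed dilate of this set, it contributes at most $C(\ell/r)\|\nu\|/\omega(Q(\bx,r))$ to $\alpha_1(\bx,r)$, and only if $Q(\bx,r)$ meets the set. Summing in $r$ and integrating in $\bx$ gives $C\|\nu\|$.
\end{proof}

\begin{lemma}\label{lem:Ealpha}
For a fixed small $R_0$ and dyadic $r\le R_0$,
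\[
E(\bx,r)\lesssim r^{n+N+1}+\sum_{r\le R\le R_0}(r/R)^{n+N+1}\alpha_1(\bx,R)\,\omega(Q(\bx,R)).
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be a test function at $(\bx,r)$. By \eqref{eq:balayage} and \eqref{eq:testdecay}, $\omega(\varphi)=\varphi(\bX_0)=O(r^{n+N+1})$. Let $\zeta_R$ be a smooth cutoff supported in $Q(\bx,R)$ and equal to $1$ on $Q(\bx,R/2)$. Writing $\varphi\zeta_R=\varphi-\varphi(1-\zeta_R)$ and using Lemma \ref{lem:bdry}(ii), we obtain
\[
c_R:=\omega(\varphi\zeta_R)/\omega(\zeta_R)=O\big((r/R)^{n+N+1}\big).
\]
The functions $\varphi_R=(\varphi-c_R)\zeta_R$ have $\omega(\varphi_R)=0$. So $\varphi_r$ is a bounded multiple of a function admissible for $\alpha_1(\bx,r)$. Similarly, $\varphi_R-\varphi_{R/2}$ is $O((r/R)^{n+N+1})$ times a function admissible for $\alpha_1(\bx,R)$. Finally, $|\varphi-\varphi_{R_0}|\lesssim r^{n+N+1}$. The claim follows from \eqref{eq:dual}.
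\end{proof}

\begin{proof}[Proof of the singularity in Theorem \ref{thm:main}]
Let $\mu_a$ be the absolutely continuous part of $\mu$. At $\mu_a$ almost every $\bx$, the ratio $\mu(Q(\bx,r))/\omega(Q(\bx,r))$ has a positive finite limit, and $\sum_r\alpha_1(\bx,r)^2<\infty$ by Lemma \ref{lem:weak}. At such a point, Lemmas \ref{lem:Ealpha} and \ref{lem:bdry}(ii) give
\[
\beta_\mu(\bx,r)\lesssim_{\bx}r+\sum_{r\le R\le R_0}(r/R)\alpha_1(\bx,R).
\]
The right-hand side is square summable, so $\mu_a$ is carried by $\cD_\mu$.
\end{proof}

\begin{proof}[Proof of (a) implies (b) in Theorem \ref{thm:Ainf}]
Let $Q_1=Q(\bx_1,r_1)$, and normalize $\omega$ so that $\omega(Q_1)=\mu(Q_1)$. For $R>r_1$ we bound $\alpha_1(\bx,R)\omega(Q(\bx,R))$ by $C\mu(Q(\bx,R))$ and use \eqref{eq:mudoubling}. Lemma \ref{lem:Ealpha} then gives, for $\bx\in Q_1$ and $r\le r_1$,
\[
\beta_\mu(\bx,r)\lesssim\frac r{r_1}+\frac{\omega(Q(\bx,r))}{\mu(Q(\bx,r))}\sum_{r\le R\le r_1}(r/R)\alpha_1(\bx,R).
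\]
By the maximal theorem, the ratio in front of the sum is at most $\Lambda$ for all $r\le r_1$, except on a set of $\mu$-measure $C\mu(Q_1)/\Lambda$. By Lemma \ref{lem:weak}, $\sum_{R\le r_1}\alpha_1^2\le\Lambda^2$ except on a set of $\omega$-measure $C\omega(Q_1)/\Lambda$. By (a), the $\mu$-measure of this set is also a small fraction of $\mu(Q_1)$.

Thus for each $\eps>0$ we have $\int_0^{r_1}\beta_\mu^2\frac{dr}r\le C_\eps$ on $Q_1$, outside a set of measure $\eps\mu(Q_1)$. The John--Nirenberg lemma for Carleson measures \cite[Lemma IV.1.12]{DS} yields (b). Its proof uses only the dyadic cubes of a doubling measure.
\end{proof}

\section{An approximate Green function}\label{sec:green}

In this section $\mu$ is arbitrary, $r$ is dyadic, and $Q=Q(\bx,r)$. We need an average of $E$ over smaller scales:
\[
E^*(\bx,r)=\sum_{\rho\le r}(\rho/r)^\theta\sum_{\by\in\cZ_\rho\cap Q(\bx,7r)}E(\by,100\rho),\qquad\beta^*=E^*/\ms .
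\]
By \eqref{eq:taylor} and \eqref{eq:packing}, $\beta^*\lesssim1$. Also $E\lesssim E^*$.

\subsection{Construction}
Let $P_{\by,\rho}$ attain the infimum in $E(\by,\rho)$. A polynomial is controlled by its integral over an exterior corkscrew cube. Hence
\begin{equation}\label{eq:poly}
\sup_{Q(\by,100\rho)}|P_{\by',\rho'}-P_{\by,100\rho}|\lesssim\rho^{-n}E(\by,100\rho)
\end{equation}
whenever $Q(\by',\rho')\subset Q(\by,100\rho)$ and $\rho'\ge\rho/10$.

For $\by\in\cZ_\rho$ consider the Whitney region $W=\Omega\cap Q(\by,5\rho)\cap\{\delta>\rho/2\}$, and put $P_W=P_{\by,\rho}$. These regions have bounded overlap. The smaller sets $\Omega\cap Q(\by,4\rho)\cap\{\delta>\rho\}$ already cover $\Omega$ near $\Sigma$. So there is a subordinate smooth partition of unity $\{\psi_W\}$ with the usual parabolic derivative bounds. Define
\[
F=\sum_W\psi_W\,(P_W-U)\quad\text{in }\Omega,\qquad F=0\quad\text{off }\Omega .
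\]

\begin{lemma}\label{lem:F}
We have
\begin{equation}\label{eq:Fclose}
\int_Q|F-(P_{\bx,r}-U)|\lesssim r^2E^*(\bx,r),\qquad\int_Q|F|\lesssim r^2\ms(\bx,r).
\end{equation}
Moreover $F=w+z$ in $Q(\bx,r/4)$, where $w$ is an adjoint solution in that cube and $\int_Q|z|\lesssim r^2E^*(\bx,r)$.
\end{lemma}

\begin{proof}
The integral in the first bound, taken over $Q\setminus\Omega$, equals $r^2E(\bx,r)$. Suppose the region $W$ of $(\by,\rho)$ meets $Q$. Then $\rho\le r$ and $\by\in Q(\bx,6r)$. For each dyadic $\rho'\in[\rho,r]$ choose $\by'\in\cZ_{\rho'}$ within $\rho'$ of $\by$. Then $W\subset Q(\by',6\rho')$, and \eqref{eq:poly} gives
\[
|P_W-P_{\bx,r}|\lesssim\sum_{\rho\le\rho'\le r}(\rho')^{-n}E(\by',100\rho')\quad\text{on }W.
\]
Integrating and summing over $W$, we bound the integral over $Q\cap\Omega$ by $C\sum(\rho')^2E(\by',100\rho')$, which is at most $Cr^2E^*$. By \eqref{eq:taylor}, $\int_Q|P_{\bx,r}-U|\lesssim r^2\ms$, because $P_{\bx,r}$ and the minimizer there are close on an exterior corkscrew cube. This gives the second bound.

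The same observation, interior estimates and \eqref{eq:poly} show that on $W$,
\begin{equation}\label{eq:Fpointwise}
|F|+\rho|\nabla F|\lesssim\rho^{-n}\ms(\by,\rho),\qquad|\cH^*F|\lesssim\rho^{-n-2}E(\by,100\rho).
\end{equation}
For the second inequality we used $\cH^*F=\sum_{W'}\cH^*(\psi_{W'}(P_{W'}-P_W))$.

Let $\zeta$ be a smooth cutoff supported in $Q$ and equal to $1$ on $Q(\bx,r/2)$. Let $\chi_\rho$ be the sum of the $\psi_W$ of size at least $\rho$. Since $\zeta\chi_\rho F\in C_c^\infty(\Omega)$,
\[
(\zeta\chi_\rho F)(\bY)=\int\cG(\bZ,\bY)\,\cH^*(\zeta\chi_\rho F)(\bZ)\,d\bZ .
\]
The terms containing derivatives of $\chi_\rho$ are supported where $\delta\approx\rho$. They have bounded $L^1$ norm by \eqref{eq:Fpointwise} and \eqref{eq:packing}. By \eqref{eq:green} their contribution at a fixed $\bY\in\Omega$ is $O(\rho^\theta)$. Letting $\rho\to0$, we get $\zeta F=w+z$, where
\[
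z=\int\cG(\bZ,\cdot)\,\zeta\,\cH^*F\,d\bZ,\qquad w=\int\cG(\bZ,\cdot)\,f_1\,d\bZ,\qquad f_1=\cH^*(\zeta F)-\zeta\cH^*F .
\]
By \eqref{eq:green} and \eqref{eq:Fpointwise}, $\int_Q|z|\lesssim r^2E^*$. The function $f_1$ is integrable on $\Omega$, again by \eqref{eq:Fpointwise} and \eqref{eq:packing}, and it vanishes in $Q(\bx,r/2)$. So $w$ is an adjoint solution in $Q(\bx,r/4)$ by \eqref{eq:green}.
\end{proof}

\subsection{Excess decay}
Let $\kappa=\kappa(\bx,r)\in\R$ minimize $\int_Q|F-\kappa v|$, and put
\[
a(\bx,r)=\frac1{r^2\omega(Q)}\int_Q|F-\kappa v|,\qquad m(\bx,r)=\frac{\ms(\bx,r)}{\omega(Q)} .
\]

\begin{proposition}\label{prop:excess}
Quantities without arguments are evaluated at $(\bx,r)$. We have $|\kappa|+a\lesssim m$. If $\varphi\in C_c^\infty(Q)$ and $|\cH\varphi|\le r^{-2}$, then
\begin{equation}\label{eq:weakclose}
|\mu(\varphi)-\kappa\,\omega(\varphi)|\lesssim(a+\beta^*m)\,\omega(Q).
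\end{equation}
If $\lambda\le1/16$ is dyadic and $\by\in Q(\bx,r/16)$, then
\begin{equation}\label{eq:decay}
a(\by,\lambda r)\le C\lambda^\theta a+C_\lambda\beta^*m,\qquad|\kappa(\by,\lambda r)-\kappa|\le Ca+C_\lambda\beta^*m,
\end{equation}
with $C$ independent of $\lambda$.
\end{proposition}

\begin{proof}
The first claim follows from \eqref{eq:Fclose} and $\int_Qv\approx r^2\omega(Q)$. Next,
\[
\mu(\varphi)-\kappa\,\omega(\varphi)=-\int(P_{\bx,r}-U-\kappa v)\,\cH\varphi ,
\]
so \eqref{eq:weakclose} also follows from \eqref{eq:Fclose}.

Apply Lemma \ref{lem:bdry}(iii) to $w-\kappa v$ in $Q(\bx,r/4)$, with $w$ from Lemma \ref{lem:F}. We obtain $h$ with $|h|\lesssim a+\beta^*m$ such that, for $Q'=Q(\by,\lambda r)$,
\[
\int_{Q'}|F-(\kappa+h)v|\le C\lambda^\theta(a+\beta^*m)\int_{Q'}v+Cr^2E^* .
\]
This is the first inequality in \eqref{eq:decay}. By minimality, $|\kappa(\by,\lambda r)-\kappa-h|\int_{Q'}v$ is at most twice the left-hand side, which gives the second.
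\end{proof}

We record \eqref{eq:weakclose} in terms of a second $\alpha$-number:
\begin{equation}\label{eq:alpha2}
\alpha_2(\bx,r):=\inf_{c\in\R}\sup_\varphi\frac{|\mu(\varphi)-c\,\omega(\varphi)|}{\ms(\bx,r)}\lesssim\frac am+\beta^* .
\end{equation}
The supremum runs over the functions $\varphi$ in Proposition \ref{prop:excess}.

\section{The Dini condition implies absolute continuity}\label{sec:suff}

\subsection{Sums over sawtooth regions}
Call a bounded Borel function $f(\bx,r)\ge0$ \emph{stable} if $f(\by,\rho)\lesssim_Cf(\bx,r)$ whenever $Q(\by,\rho)\subset Q(\bx,r)$ and $r\le C\rho$. Both $\beta^\sharp$ and $\alpha_2$ are stable. For a stable function, Dini integrals and dyadic sums converge together.

Let $K\subset\Sigma$ be compact, let $r_1$ be dyadic, and let $K^+$ be the $200r_1$-neighborhood of $K$. We consider pairs $i=(\by_i,\rho_i)$ with $\rho_i\le r_1$ and $\by_i\in\cZ_{\rho_i}$, and we write $\ms_i=\ms(\by_i,\rho_i)$. Put
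\[
\cT=\{i:\dist(\by_i,K)\le20\rho_i\},\qquad\partial\cT=\{i:20\rho_i<\dist(\by_i,K)\le100\rho_i\},
\]
\[
\|f\|_\cT^2=\sum_{i\in\cT}f(\by_i,100\rho_i)^2\ms_i .
\]
The cubes $Q(\by_i,2\rho_i)$ with $i\in\partial\cT$ have bounded overlap. We call $(K,r_1)$ \emph{regular} if
\begin{equation}\label{eq:regular}
\ms_i\le C\mu(Q(\by_i,\rho_i))\qquad\text{for all }i\in\cT\cup\partial\cT .
\end{equation}
In that case $\sum_{\partial\cT}\ms_i\lesssim\mu(K^+)$. Constants below may depend on the one in \eqref{eq:regular}. A point $\bx$ is regular if $(\{\bx\},r_1)$ is regular for some $r_1$.

\begin{lemma}\label{lem:exhaust}
Let $f$ be stable, and let $B$ be a Borel set of regular points at which $\sum_rf(\bx,r)^2<\infty$. Up to a $\mu$-null set, $B$ is a countable union of compact sets $K$ such that, for some $r_1$, the pair $(K,r_1)$ is regular and $\|f\|_\cT<\infty$.
\end{lemma}

\begin{proof}
Exhaust $B$ by compact sets $K'$ on which the sum is bounded. Exhaust each $K'$ by compact sets $K$ on which regularity holds uniformly and $\mu(K'\cap Q(\bx,\rho))\ge\frac12\mu(Q(\bx,\rho))$ for $\rho\le r_1$. For $i\in\cT$ choose $\bx\in K$ within $20\rho_i$ of $\by_i$. Then
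\[
f(\by_i,100\rho_i)^2\ms_i\lesssim\int_{K'\cap Q(\bx,\rho_i)}f(\cdot,128\rho_i)^2\,d\mu .
\]
At each scale the domains of integration have bounded overlap, so the sum over $i$ is finite.
\end{proof}

\begin{lemma}\label{lem:tails}
If $(K,r_1)$ is regular, then
\[
\int_K\sum_{r\le r_1}\beta^*(\bx,r)^2\,d\mu(\bx)\lesssim\|\beta^\sharp\|_\cT^2+\mu(K^+).
\]
\end{lemma}

\begin{proof}
Let $\bx\in K$, and consider a pair $(\by,\rho)\notin\cT$ occurring in $E^*(\bx,r)$. Choose a dyadic $\rho_i$ with $21\rho_i<\dist(\by,K)\le42\rho_i$, and choose $\by_i\in\cZ_{\rho_i}$ within $\rho_i$ of $\by$. Then $i\in\partial\cT$ and $\rho\le2\rho_i$. By \eqref{eq:taylor} and \eqref{eq:packing}, all pairs attached to a given $i$ contribute at most $C(\rho_i/r)^\theta\ms_i$ to $E^*$.

Put $f_i=\beta^\sharp(\by_i,100\rho_i)$ on $\cT$ and $f_i=1$ on $\partial\cT$. Then $E^*(\bx,r)\lesssim\sum(\rho_i/r)^\theta f_i\ms_i$, where the sum runs over $i\in\cT\cup\partial\cT$ with $\rho_i\le r$ and $\by_i\in Q(\bx,8r)$. By Cauchy--Schwarz and \eqref{eq:packing},
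\[
\beta^*(\bx,r)^2\lesssim\ms(\bx,r)^{-1}\sum(\rho_i/r)^\theta f_i^2\ms_i .
\]
Since $\int_{Q(\by_i,8r)}\ms(\bx,r)^{-1}d\mu(\bx)\lesssim1$, it remains to integrate in $\bx$ and to sum over $r\ge\rho_i$.
\end{proof}

\subsection{An entropy estimate}
Below, $d\omega/d\mu$ is the density of the absolutely continuous part of $\omega$ with respect to $\mu$, and $\log^-=\max(-\log,0)$.

\begin{lemma}\label{lem:entropy}
If $(K,r_1)$ is regular, then
\[
\int_K\log^-\frac{d\omega}{d\mu}\,d\mu\lesssim\|\alpha_2\|_\cT^2+(\mu+\omega)(K^+)+\sum_{i\in\cT,\ \rho_i=r_1}\ms_i\log^-\frac{\omega(Q(\by_i,r_1))}{\ms_i}.
\]
The constant does not change if $\omega$ is multiplied by a positive number.
\end{lemma}

\begin{proof}
At each scale $\rho$, take a smooth partition of unity $\{\varphi_i\}$ on $\Sigma$ with the usual derivative bounds, such that $\varphi_i$ is supported in $Q(\by_i,2\rho)$ and $\varphi_i\gtrsim1$ on $Q(\by_i,\rho)$. Put
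\[
D_i=\omega(\varphi_i)/\mu(\varphi_i),\qquad I_\rho=\sum_{i\in\cT,\ \rho_i=\rho}\mu(\varphi_i)\log D_i .
\]
Consider $i$ of scale $\rho$ and $j$ of scale $\rho/2$ such that the supports of $\varphi_i$ and $\varphi_j$ meet. If $j\in\cT$, then $i\in\cT$. If $i\in\cT$, then $j\in\cT\cup\partial\cT$, and $D_i\approx D_j$. Let
\[
p=\mu(\varphi_i\varphi_j),\qquad q=\omega(\varphi_i\varphi_j),\qquad f_{ij}(D)=p\log D+q/D-p .
\]
The choice of $D_i$ and $D_j$ gives the exact identities
\[
\sum_jf_{ij}(D_i)=\mu(\varphi_i)\log D_i,\qquad\sum_if_{ij}(D_j)=\mu(\varphi_j)\log D_j .
\]

Suppose $i,j\in\cT$, and let $\alpha=\alpha_2(\by_i,100\rho)$, with optimal constant $c$. Testing with $\varphi_i$, $\varphi_j$ and $\varphi_i\varphi_j$ gives
\[
|1/D_i-c|+|1/D_j-c|\lesssim\alpha/D_i,\qquad|p-cq|\lesssim\alpha\ms_i .
\]
Hence $|D_i-D_j|\lesssim\alpha D_i$. For $D$ between $D_i$ and $D_j$ we have $|f_{ij}'(D)|=|p-q/D|/D\lesssim\alpha\ms_i/D_i$. Therefore
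\[
|f_{ij}(D_i)-f_{ij}(D_j)|\lesssim\alpha^2\ms_i .
\]
If instead $i\in\cT$ and $j\in\partial\cT$, then $f_{ij}(D_i)\le pD_i+q/D_i\lesssim(\omega+\mu)(\varphi_j)$.

Summing over the pairs and over the scales, we obtain
\[
I_\rho\ge I_{r_1}-C\|\alpha_2\|_\cT^2-C(\mu+\omega)(K^+)\qquad\text{for all }\rho\le r_1 .
\]
The positive terms of $I_\rho$ add up to at most $\omega(K^+)$, because $\log D\le D$. So $\sum\mu(\varphi_i)\log^-D_i$, taken over the $i\in\cT$ of scale $\rho$, is bounded by a multiple of the right-hand side of the lemma. If $\bx\in K$ and $\varphi_i(\bx)>0$, then $i\in\cT$ and $D_i\approx\omega(Q(\bx,\rho))/\mu(Q(\bx,\rho))$. Fatou's lemma finishes the proof.
\end{proof}

\subsection{Arbitrary measures}
The next lemma replaces a doubling hypothesis.

\begin{lemma}\label{lem:pointwise}
Suppose that $\beta^\sharp(\bx,r)\to0$ and $\liminf_{r\to0}m(\bx,r)>0$. Then $\bx$ is regular. If also $\sum_r\beta^*(\bx,r)^2<\infty$, then $\sum_r\alpha_2(\bx,r)^2<\infty$.
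\end{lemma}

\begin{proof}
The terms of $E^*(\bx,r)$ with $\rho\ge2^{-l}r$ add up to at most $C_lE(\bx,128r)$. The others add up to at most $C2^{-l\theta}\ms(\bx,r)$. Hence $\beta^*(\bx,r)\to0$.

Let $r_k=\lambda^kr_0$, and use the subscript $k$ for quantities at $(\bx,r_k)$. By the definition of $\ms$,
\[
\ms_{k+1}\le(2\lambda)^{n+N}\ms_k+\mu(Q(\bx,r_k/2)).
\]
We estimate the last term by \eqref{eq:weakclose}. Since $N>\gamma$, we can fix $\lambda$ so small that, for all large $k$, this inequality and \eqref{eq:decay} give
\[
a_{k+1}\le\tfrac14a_k+\eps_km_k,\qquad|\kappa_{k+1}-\kappa_k|\le Ca_k+\eps_km_k,\qquad m_{k+1}\le\tfrac13m_k+C_1(|\kappa_k|+a_k).
\]
Here $\eps_k=C_\lambda\beta_k^*\to0$. After decreasing $r_0$, these inequalities hold for all $k\ge0$.

Put $\bar m_k=\max_{j\le k}2^{j-k}m_j$. The first inequality gives
\[
a_k\le\tau_k\bar m_k,\qquad\tau_k=C2^{-k}+4\sum_{j<k}2^{j-k}\eps_j\to0 .
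\]
So for large $k$,
\[
\bar m_{k+1}\le\max\big(\tfrac12\bar m_k,\ \tfrac25\bar m_k+C_1|\kappa_k|\big),\qquad|\kappa_{k+1}-\kappa_k|=o(\bar m_k).
\]
If $\bar m_k>10C_1|\kappa_k|$, then $\bar m_{k+1}\le\bar m_k/2$. This cannot happen for all large $k$, since $\liminf m_k>0$. If $\bar m_k\le10C_1|\kappa_k|$ for a large $k$, then $\bar m_{k+1}\le5C_1|\kappa_k|\le10C_1|\kappa_{k+1}|$, so the inequality persists. Since also $|\kappa_k|\lesssim m_k$, we conclude that eventually
\[
m_k\approx\bar m_k\approx|\kappa_k|,\qquad a_k\lesssim\tau_km_k .
\]

Let $\rho$ be small and $\|\by-\bx\|\le100\rho$. Choose $k$ with $128\rho\le r_k<128\rho/\lambda$, and apply \eqref{eq:weakclose} to a nonnegative bump function on $Q(\by,\rho)$. The error is $o(m_k)\,\omega(Q(\bx,r_k))$. It follows that $\kappa_k>0$ and $\mu(Q(\by,\rho))\gtrsim\ms_k$. Thus $\bx$ is regular.

Finally, \eqref{eq:alpha2} gives $\alpha_2(\bx,r_k)\lesssim\tau_k+\beta^*_k$, which is square summable if $\beta_k^*$ is. Stability takes care of the intermediate scales.
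\end{proof}

\begin{proof}[Proof of the absolute continuity in Theorem \ref{thm:main}]
On $\cD_\mu$ we have $\sum_r\beta^\sharp(\bx,r)^2<\infty$. Moreover $\liminf m(\bx,r)>0$ at $\mu$ almost every point, because $d\omega/d\mu$ is finite almost everywhere. By Lemma \ref{lem:pointwise}, almost every point of $\cD_\mu$ is regular.

Lemma \ref{lem:exhaust} with $f=\beta^\sharp$ and Lemma \ref{lem:tails} show that $\sum_r\beta^*(\bx,r)^2<\infty$ almost everywhere on $\cD_\mu$. By Lemma \ref{lem:pointwise}, the same is true of $\alpha_2$. Now Lemma \ref{lem:exhaust} with $f=\alpha_2$ and Lemma \ref{lem:entropy} show that $d\omega/d\mu>0$ at $\mu$ almost every point of $\cD_\mu$. This means that $\mu|_{\cD_\mu}\ll\omega$.
\end{proof}

\subsection{Doubling measures}
\begin{proof}[Proof of (b) implies (a) in Theorem \ref{thm:Ainf}]
All pairs $(K,r_1)$ are now regular, with a uniform constant. By (b) and Lemma \ref{lem:tails}, $\beta^*$ satisfies the dyadic Carleson condition
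\begin{equation}\label{eq:carlstar}
\int_{Q(\bx_1,2R)}\sum_{r\le R}\beta^*(\bx,r)^2\,d\mu(\bx)\lesssim\mu(Q(\bx_1,R)).
\end{equation}
We show that $a/m$ does too. Put $e=\min(a/m,\eps_0)$, and recall that $a/m\lesssim1$. We choose small constants $c_1$ and $\eps_0$ first, and then $\lambda$. The aim is the inequality
\begin{equation}\label{eq:onestep}
e(\by,\lambda r)\le\tfrac12e(\bx,r)+C_\lambda\beta^*(\bx,r),\qquad\by\in Q(\bx,r/16).
\end{equation}
If $m(\by,\lambda r)\ge c_1m(\bx,r)$, then \eqref{eq:onestep} follows from \eqref{eq:decay}, provided $\lambda^\theta$ is small compared with $c_1\eps_0$.

Next, \eqref{eq:onestep} holds for every $\by$ if $e(\bx,r)<\eps_0$. This is trivial unless $\beta^*(\bx,r)$ is small in terms of $\lambda$. In that case \eqref{eq:weakclose} and doubling give $\kappa(\bx,r)\gtrsim m(\bx,r)$. Then \eqref{eq:decay} gives
\[
m(\by,\lambda r)\gtrsim|\kappa(\by,\lambda r)|\gtrsim m(\bx,r),
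\]
with constants independent of $\lambda$, and the previous case applies.

Partition $\Sigma$ into the Voronoi cells $V$ of $\cZ_{r/64}$. The cell of $\bz$ has diameter at most $r/32$ and contains $\Sigma\cap Q(\bz,r/128)$. Cover $\Sigma\cap Q(\bz,r/256)$ by cubes of radius $\lambda r$, centered in that set, with bounded overlap. For one of them, say $Q'$, we have $\mu(Q')/\omega(Q')\gtrsim m(\bz,r)$, with a constant independent of $\lambda$. So if $c_1$ is small, \eqref{eq:onestep} holds for all $\bx\in V$ and $\by\in Q'$. Note that $\Sigma\cap Q'\subset V$ and $\mu(Q')\ge2c_\lambda\mu(V)$ for some $c_\lambda>0$.

Distinguishing the cases $e(\bx,r)<\eps_0$ and $e(\bx,r)=\eps_0$, we conclude that
\[
\fint_Ve(\cdot,\lambda r)^2\,d\mu\le(1-c_\lambda)\,e(\bx,r)^2+C_\lambda\beta^*(\bx,r)^2\qquad\text{for all }\bx\in V .
\]
Let $r_k=\lambda^kR$ and $Y_k=\int_{Q(\bx_1,R+r_k)}e(\cdot,r_k)^2\,d\mu$. We average over $\bx\in V$ and sum over the cells that meet $Q(\bx_1,R+r_{k+1})$. This gives
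\[
Y_{k+1}\le(1-c_\lambda)Y_k+C_\lambda\int_{Q(\bx_1,2R)}\beta^*(\cdot,r_k)^2\,d\mu .
\]
By \eqref{eq:carlstar}, $\sum_kY_k\lesssim\mu(Q(\bx_1,R))$. By \eqref{eq:alpha2} and stability, $\alpha_2$ satisfies the Carleson condition.

Apply Lemma \ref{lem:entropy} with $K=\Sigma\cap\overline Q$ and $r_1$ comparable to the radius of $Q$, after normalizing $\omega(Q)=\mu(Q)$. We obtain
\[
\fint_Q\log^-\Big(\frac{\mu(Q)}{\omega(Q)}\frac{d\omega}{d\mu}\Big)\,d\mu\le C .
\]
By Chebyshev's inequality, $\mu(B)>\eps\mu(Q)$ implies $\omega(B)>\frac\eps2e^{-2C/\eps}\omega(Q)$ for $B\subset Q$. This is (a).
\end{proof}

\section{Regularity in time implies the Dini condition}\label{sec:geom}

\subsection{Graphs}
Write $\bY=(y_0,y,s)\in\R\times\R^{n-1}\times\R$, and let $\Omega=\{y_0>f(y,s)\}$ with $f\in Lip(1,1/2)$. Let $\check\beta(R)$ be the coordinate beta number of \cite{BEFS} below $\bx$. It is the $L^2$ average distance, divided by $R$, from $f$ to the best affine function $A_R(y)$ on the parabolic cube of radius $R$.

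\begin{proposition}\label{prop:graph}
Let $\mu$ be the image of $dy\,ds$ on a bounded portion of the graph containing a neighborhood of $\bx$. Then $\beta_\mu(\bx,r)\lesssim r+\sum_{r\le R\le R_0}(r/R)\check\beta(R)$.
\end{proposition}

\begin{proof}
Let $\varphi=\Gamma*h$ be a test function at $(\bx,r)$. The average of $|f-A_r|$ at scale $R$ is at most $CR\sum_{r\le R'\le R}\check\beta(R')$. By \eqref{eq:testdecay}, replacing $\mu(\varphi)$ by $\int\varphi(A_r(y),y,s)\,dy\,ds$ therefore costs at most $r^{n+1}$ times the asserted bound.

The function $\cH^*(y_0-A_r)_+$ is a multiple of the flat measure on the graph of $A_r$. So the last integral equals $-c\int h\,(y_0-A_r)_+$ with $c\approx1$. On the support of $h$ we have $(y_0-A_r)_+\le|f-A_r|$. Hence this term is $O(r^{n+1}\check\beta(r))$.
\end{proof}

\subsection{Harmonic measure of the slices}
We use the elliptic counterparts of Lemma \ref{lem:bdry} from \cite{JK}, decreasing $\theta$ if necessary.

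\begin{lemma}\label{lem:slices}
Let $G_1,G_2$ be the Green functions of two slices $D_1,D_2$ with a common pole at a fixed distance from both boundaries. Suppose that the signed distances of $D_1$ and $D_2$ differ by at most $h$. Let $x\in\partial D_1$ and $S(r)=\sup_{B(x,r)}G_1$. For $Ch\le r\le R_0$,
\[
G_2\le G_1+C(h/r)^\theta S(r)\quad\text{in }B(x,r).
\]
\end{lemma}

\begin{proof}
We show by induction over $R=4^{-k}R_0\ge Ch$ that
\[
G_2\le a_RG_1+T(h/R)^\theta S(R)\quad\text{in }B(x,R),\qquad a_R-1\lesssim T(h/R)^\theta ,
\]
where $T$ is a large constant. For $R=R_0$ this follows from the maximum principle, since $G_2\lesssim h^\theta$ off $D_1$.

Assume the claim for $R$. For $R\ge Ch$ it gives $G_2\le3S(R)$ in $B(x,R)$. So $G_2\le C_2(h/R)^\theta S(R)$ in $B(x,R/2)\setminus D_1$, with $C_2$ independent of $T$. The function
\[
\big(G_2-a_RG_1-C_2(h/R)^\theta S(R)\big)_+
\]
is subharmonic in $B(x,R/2)$, vanishes off $D_1$, and is at most $T(h/R)^\theta S(R)$. By the boundary Harnack principle it is at most $CT(h/R)^\theta G_1$ in $B(x,R/4)$. As $S(R)\lesssim S(R/4)$, the claim for $R/4$ follows with $a_{R/4}=a_R+CT(h/R)^\theta$, provided $T$ is large.
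\end{proof}

Let $\bx=(x,t)\in\Sigma$ and $Q=Q(\bx,r)$. Apply the lemma to $\Omega_t$ and $\Omega_s$ at radius $Cr$ for $|s-t|<r^2$. Apply it also with the roles reversed for $|s-t|<cr^2$. Moving a pole only costs a bounded factor, so we obtain
\begin{equation}\label{eq:eta}
\eta(Q)\approx r^2\eta_t(B(x,r))\approx r^n\sup_QG\approx r^n\Big(\fint_QG^2\Big)^{1/2}.
\end{equation}
In particular $\eta$ satisfies \eqref{eq:mudoubling} if $N_0$ is large, and $b$ is stable.

\begin{proof}[Proof of Theorem \ref{thm:slices}]
Let $\varphi=\Gamma*h$ be a test function at $(\bx,r)$. We have $\Delta G(\cdot,t)=\eta_t-\delta_{p(t)}$, $\Delta\varphi=\partial_t\varphi-h$ and $hG=0$. Hence
\[
\eta(\varphi)=\int_J\int G\,\partial_t\varphi\,dX\,dt+O(r^{n+N+1}).
\]
With the cutoffs of Lemma \ref{lem:Ealpha}, split $\varphi$ into pieces $\varphi^R$ supported in $Q(\bx,R)$, $r\le R\le R_0$, and a remainder that contributes $O(r^{n+N+1})$. The pieces satisfy
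\[
R^2\Big(\fint_{Q(\bx,R)}|\partial_t\varphi^R|^2\Big)^{1/2}\lesssim(r/R)^{n+N+1},\qquad\int G_0(X)\,\partial_t\varphi^R=0\quad\text{for every }G_0 .
\]
By \eqref{eq:eta}, the piece $\varphi^R$ contributes at most $C(r/R)^{n+N+1}b(\bx,R)\,\eta(Q(\bx,R))$. Thus
\[
\beta_\eta(\bx,r)\lesssim r+\sum_{r\le R\le R_0}(r/R)\,b(\bx,R).
\]
The Dini and Carleson conditions pass from $b$ to $\beta_\eta$, and Theorems \ref{thm:main} and \ref{thm:Ainf} apply.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
In cases (i) and (ii) we take the pole locally constant. In case (i), Lemma \ref{lem:slices}, applied in both directions, gives $b(\bx,r)\lesssim r^\eps$ for some $\eps>0$.

In case (ii), $G$ and $d$ are monotone in $t$. Let $|\partial_tG|$ denote the variation measure. By \eqref{eq:eta},
\[
b(\bx,r)^2\eta(Q)\lesssim r^{-2}\int_Q|G(X,s)-G(X,t)|\,dX\,ds\lesssim|\partial_tG|(Q).
\]
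With $Q_1=Q(\bx_1,r_1)$ and $Q_2=Q(\bx_1,2r_1)$, Fubini's theorem gives
\[
\int_{Q_1}\sum_{r\le r_1}b^2\,d\eta\lesssim\sum_{r\le r_1}|\partial_tG|\big(Q_2\cap\{|d|\le(1+L)r\}\big).
\]
Each line parallel to the time axis meets the last set in an interval. On this interval $G$ is monotone and at most $C(r/r_1)^\theta\sup_{Q_1}G$. So the sum is at most $Cr_1^n\sup_{Q_1}G\approx\eta(Q_1)$.

In case (iii) take $p(t)=p_0+g(t)$, so that $G(X,t)=G_D(X-g(t))$. Translation by $y$ changes $G_D$ in $L^2$ by at most $|y|$ times the local $L^2$ norm of $\nabla G_D$. Caccioppoli's inequality then gives
\begin{equation}\label{eq:bg}
b((x,t),r)\lesssim\beta_g(t,r).
\end{equation}

For the last assertion, Makarov's theorem \cite{Mak} says that $\eta_t$ has lower local dimension $1$ almost everywhere. By \eqref{eq:eta}, $\eta$ has lower local dimension $3$ almost everywhere. The same is true of the equivalent measure $\omega$.
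\end{proof}

\section{The converse for rigid motions}\label{sec:rigid}

We prove Theorem \ref{thm:rigid}. Take $p(t)=p_0+g(t)$, so that $\eta$ is the image of $\omega_D\times dt$, where $\omega_D$ is the harmonic measure of $D$. Absolute continuity on the Dini set of $g$ follows from \eqref{eq:bg} and Theorem \ref{thm:slices}. For the converse we linearize $\beta_\eta$ in $g$. We assume $L\le1$ and fix $N$ so large that $\omega_D$ is doubling with exponent $n+N-2$.

Rescalings of an NTA domain at boundary points subconverge. Their normalized Green functions converge locally uniformly, and their normalized harmonic measures converge weakly. This is a standard consequence of the estimates in \cite{JK}; see \cite{KT}. If the scales tend to zero, the limit is a domain $D'$ that is NTA at all scales, with $0\in\partial D'$. It carries a positive harmonic function $G'$ that vanishes off $D'$, and the limit measure is $\nu=\Delta G'$.

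\subsection{A Liouville theorem}
For real $\tau\ne0$ let $R_\tau=(i\tau-\Delta)^{-1}$ on $\R^n$. Its kernel decays exponentially.

\begin{lemma}\label{lem:liouville}
Let $D'$ be a blow-up of $D$ and let $\tau\ne0$. The vectors $\int\nabla R_\tau\phi\,d\nu$, where $\phi\in C_c^\infty(\R^n\setminus\overline{D'})$, span $\mathbb C^n$.
\end{lemma}

\begin{proof}
Otherwise they are all annihilated by some $e\in\mathbb C^n\setminus\{0\}$. Put $q=e\cdot\nabla G'\in L^2_{loc}$ and $z=R_\tau q\in H^2_{loc}(\R^n)$. Then
\[
0=\int e\cdot\nabla R_\tau\phi\,d\nu=\int G'\,e\cdot\nabla(i\tau R_\tau\phi-\phi)=-i\tau\int\phi\,z .
\]
So $z=0$ almost everywhere off $D'$. Put $S(\rho)=\sup_{B_\rho}G'$ and $Z(\rho)=(\fint_{B_\rho}|z|^2)^{1/2}$. Caccioppoli's inequality for $G'$ and the decay of the kernel give $Z(\rho)\lesssim S(\rho)/\rho$ for $\rho\ge1$.

Let $\zeta$ be a cutoff for $B_\rho$ supported in $B_{2\rho}$. Poincar\'e's inequality and the exterior corkscrew condition show that $\zeta^4z\in H^2_0(D')$: the errors from cutting off at distance $\eps$ from $\partial D'$ are controlled by the $H^2$ norm on the $C\eps$-neighborhood of $\partial D'$. Since $q=i\tau z-\Delta z$ is harmonic in $D'$, we get
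\[
\int(i\tau z-\Delta z)\,\Delta(\zeta^4\bar z)=0 .
\]
The principal terms are $-i\tau\int\zeta^4|\nabla z|^2$ and $-\int\zeta^4|\Delta z|^2$. One is imaginary and the other is real, so they cannot cancel. Young's inequality gives
\[
\int\zeta^4(|\nabla z|^2+|\Delta z|^2)\lesssim_\tau\rho^{-2}\int_{B_{2\rho}}|z|^2+\rho^{-2}\int\zeta^2|\nabla z|^2 .
\]
An integration by parts shows that $\int\zeta^2|\nabla z|^2\lesssim\int\zeta^4|\Delta z|^2+\int_{B_{2\rho}}|z|^2$. Hence for large $\rho$,
\begin{equation}\label{eq:cacc}
\int_{B_\rho}|\nabla z|^2\lesssim_\tau\rho^{-2}\int_{B_{2\rho}}|z|^2 .
\end{equation}

Suppose $z\not\equiv0$. The function $\rho^{1/2}Z(\rho)/S(\rho)$ is eventually positive and tends to $0$. So there are $\rho_j\to\infty$ at which it equals its supremum over $[\rho_j,\infty)$. Pass to a subsequence such that $D'/\rho_j\to D''$ and $G'(\rho_j\,\cdot)/S(\rho_j)\to G''$. By \eqref{eq:cacc}, the functions $z_j=z(\rho_j\,\cdot)/Z(\rho_j)$ are bounded in $H^1_{loc}$. They subconverge strongly in $L^2_{loc}$ to some $z''\ne0$ that vanishes off $D''$ and satisfies
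\[
\Big(\fint_{B_\rho}|z''|^2\Big)^{1/2}\le\rho^{-1/2}\sup_{B_\rho}G'',\qquad\rho\ge1 .
\]
Inside the rescaled domains $i\tau\Delta z_j=\rho_j^{-2}\Delta^2z_j$, so $z''$ is harmonic in $D''$. The boundary Harnack principle gives $|z''|\lesssim\rho^{-1/2}G''$ in $B_{\rho/4}$ for every $\rho\ge1$. Thus $z''=0$, a contradiction.

Therefore $z=0$ and $q=0$. The real or the imaginary part of $e$ is a nonzero direction in which $G'$ is constant. Then $D'=\{G'>0\}$ is invariant in that direction, contrary to the hypothesis on $D$.
\end{proof}

\subsection{The linearized estimate}
Fix $x\in\partial D$ and $r>0$. Let $D_{x,r}=(D-x)/r$, and let $\nu_{x,r}$ be the rescaled measure $\omega_D$, normalized to give mass $1$ to $B_1$. Then $\nu_{x,r}(B_R)\lesssim R^{n+N-2}$ for $R\ge1$.

Let $\mathcal F_A$ be the class of smooth functions $h$ with $\|h\|_{C^2}\le A$ that are supported in $Q(0,A)\cap\{\dist(X,D_{x,r})\ge1/A\}$ and annihilate all polynomials of parabolic degree at most $N$. For a $1/2$-H\"older path $\xi$ with mean zero on $(-1,1)$, put
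\[
\ell_h(\xi)=\iint\xi(s)\cdot\nabla(\Gamma*h)(X,s)\,d\nu_{x,r}(X)\,ds,
\]
\[
\cN(\xi)^2=\sum_{R\ge1}R^{-1}\beta_\xi(0,R)^2+\sum_{\rho<1}\rho\fint_{-1}^1\beta_\xi(s,\rho)^2\,ds .
\]
Telescoping the means gives
\begin{equation}\label{eq:xigrowth}
\Big(\fint_{|s|<R^2}|\xi|^2\Big)^{1/2}\lesssim R^{3/2}\cN(\xi),\qquad R\ge1 .
\end{equation}
By \eqref{eq:testdecay}, the part of $\ell_h(\xi)$ coming from $\|(X,s)\|\approx R$ is $O_A(R^{-1/2}\cN(\xi))$.

\begin{lemma}\label{lem:linear}
For every $\eps>0$ there is $A$ such that, for all $x\in\partial D$, $r\le1/A$ and $\xi$ as above,
\[
\beta_\xi(0,1)\le A\sup_{h\in\mathcal F_A}|\ell_h(\xi)|+\eps\,\cN(\xi).
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $x_j,r_j,\xi_j$ with $A=j$ and $\cN(\xi_j)=1$. Along a subsequence, $D_{x_j,r_j}$ converges to a blow-up $D'$, and $\xi_j\to\xi$ weakly in $L^2_{loc}$. The second sum in $\cN$ shows that on $(-1,1)$ the path $\xi_j$ is within $C\rho^{1/2}$ in $L^2$ of its averages over intervals of length $\rho^2$. So the convergence is strong there, and $\beta_\xi(0,1)\ge\eps$.

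The limit satisfies \eqref{eq:xigrowth} with $\cN$ replaced by $1$, and
\begin{equation}\label{eq:limit}
\iint\xi(s)\cdot\nabla(\Gamma*h)\,d\nu\,ds=0
\end{equation}
whenever $h=\phi(X)\chi(s)$, with $\phi\in C_c^\infty(\R^n\setminus\overline{D'})$ and $\chi$ the $N$-th derivative of a function in $C_c^\infty(\R)$. By a partition of unity in $s$ and the polynomial growth of $\xi$ and $\nu$, this extends to $N$-th derivatives of Schwartz functions. In particular it holds if $\hat\chi\in C_c^\infty(\R\setminus\{0\})$.

The Fourier transform of $s\mapsto\int\nabla(\Gamma*h)(\cdot,s)\,d\nu$ is $\hat\chi(\tau)\int\nabla R_\tau\phi\,d\nu$. By Lemma \ref{lem:liouville}, every smooth $\mathbb C^n$-valued function supported near a given $\tau\ne0$ is a sum of $n$ such transforms. So \eqref{eq:limit} shows that $\hat\xi$ is supported at the origin, and $\xi$ is a polynomial. Its growth is sublinear by \eqref{eq:xigrowth}, so it is constant. This contradicts $\beta_\xi(0,1)\ge\eps$.
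\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of the singularity in Theorem \ref{thm:rigid}]
Fix $x\in\partial D$. For $t$ in a compact subset of $J$ and small $r$, let
\[
\xi_{t,r}(s)=\big(g(t+r^2s)-\bar g\big)/r ,
\]
where $\bar g$ is the mean of $g$ over $|s-t|<r^2$. Then $|\xi_{t,r}(s)|\lesssim L(1+|s|^{1/2})$. Write $\tilde\beta(t,r)=\beta_\eta((x+g(t),t),r)$.

Let $h\in\mathcal F_A$ and $\varphi=\Gamma*h$. If $L$ is small in terms of $A$, then $h$ is supported outside the rescaled moving domain. By \eqref{eq:dual},
\[
\Big|\iint\varphi(X+\xi_{t,r}(s),s)\,d\nu_{x,r}(X)\,ds\Big|\lesssim_A\tilde\beta(t,2Ar)+O(r),
\]
where $O(r)$ accounts for the times outside $J$. We expand the integrand in $\xi_{t,r}$.

The function $\int\varphi(\cdot,s)\,ds$ is harmonic in $D_{x,r}$. So the term of order zero is the value of this function at the rescaled pole, which is $O_A(r^{n+N-1})$, times the total mass of $\nu_{x,r}$, which is $O(r^{-n-N+2})$. The linear term is $\ell_h(\xi_{t,r})$. By \eqref{eq:testdecay} and \eqref{eq:xigrowth}, the remainder is at most
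\[
C_A\sum_{R\ge1}R^{-3}\fint_{|s|<R^2}|\xi_{t,r}|^2\lesssim_AL\,\cN(\xi_{t,r}).
\]
Lemma \ref{lem:linear} now gives
\begin{equation}\label{eq:absorb}
\beta_g(t,r)\le C_A\tilde\beta(t,2Ar)+O(r)+(\eps+C_AL)\,\cN(\xi_{t,r}).
\end{equation}

Let $T_x=\{t\in J:(x+g(t),t)\in\cD_\eta\}$. For compact $K\subset J$ put $K_r=\{t:\dist(t,K)\le r^2\}$. The proof of Lemma \ref{lem:exhaust}, carried out on the line, exhausts almost all of $T_x$ by compact sets $K$ such that, for some $r_1$,
\[
\sum_{r\le r_1}\int_{K_r}\tilde\beta(t,2Ar)^2\,dt<\infty .
\]
Put $Y(r)=\int_{K_r}\beta_g(t,r)^2\,dt$. Since $\beta_g\le1$, the definition of $\cN$ gives
\[
\int_{K_r}\cN(\xi_{t,r})^2\,dt\le\sum_{r\le R\le r_1}\frac rR\,Y(R)+C\sum_{\rho<r}\frac\rho r\big(Y(\rho)+|K_{2r}\setminus K_\rho|\big)+C_K\,r ,
\]
with an absolute constant $C$. We have $\sum_{\rho<r\le r_1}(\rho/r)|K_{2r}\setminus K_\rho|\lesssim|K_{2r_1}|$.

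Let $Y=\sum_{r_2\le r\le r_1}Y(r)$, which is finite. The terms above with $\rho<r_2$ add up to a bounded quantity, uniformly in $r_2$. Squaring \eqref{eq:absorb}, integrating and summing, we obtain
\[
Y\le C_{A,K}+C(\eps+C_AL)^2\,Y .
\]
Choose first $\eps$, which fixes $A$, and then $L_0$, so that the last term can be absorbed. These choices depend only on $D$. Letting $r_2\to0$, we find that $\int_0^1\beta_g(t,r)^2\frac{dr}r<\infty$ for almost every $t\in K$, hence for almost every $t\in T_x$.

By Fubini's theorem, $\eta$ almost every point of $\cD_\eta$ has a time coordinate at which $g$ satisfies the Dini condition. Off $\cD_\eta$ we have $\eta\perp\omega$ by Theorem \ref{thm:main}.
\end{proof}

\end{document}
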